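\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[vmargin=25mm,hmargin=22mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
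\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Anti-self-dual classes and the period map]{Anti-self-dual classes and the triviality of the period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a closed, connected, oriented four-manifold. Shevchishin and Smirnov showed that, when $b_2^+\le 3$, the classes dual to disjoint $(-1)$-spheres are anti-self-dual for some Riemannian metric. We determine the space of all such metrics, for every $b_2^+$ and every negative-definite space of real classes. It is homeomorphic to Hilbert space, even if the metric is prescribed outside a connected open set carrying the classes. Furthermore, the period map of $X$ is a topologically trivial bundle with Hilbert space fiber, although it can have critical points.
\end{abstract}

\maketitle

\section{Main result}\label{main}
Let $X$ be a closed, connected, oriented smooth $4$-manifold. A Riemannian metric $g$ splits the $2$-forms into self-dual (SD) and anti-self-dual (ASD) ones, $\Lambda^2=\Lambda^+\oplus\Lambda^-$. We identify a cohomology class with its harmonic representative and write
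\[
H^2(X;\R)=\cH^+_g\oplus\cH^-_g,\qquad e=e^++e^-,
\]
where $\cH^+_g$ and $\cH_g^-$ consist of the closed SD and ASD forms. With respect to the cup product $a\cdot b$, these are orthogonal subspaces, positive- and negative-definite respectively, of dimensions $b_2^\pm$. Spaces of metrics carry the $C^\infty$-topology, and $\ell^2$ is the separable Hilbert space.
\smallskip

Suppose that $E_1,\dots,E_n\subset X$ are disjoint embedded $(-1)$-spheres and that $b_2^+\le3$. Shevchishin and Smirnov \cite{SS1} proved that the dual classes are ASD for some metric, and in \cite{SS2} they did the same for $(-2)$-spheres. We remove the hypotheses on $b_2^+$ and on the classes, localize the construction, and describe the whole space of solutions.

\begin{theorem}\label{t:main}
Let $V\subset H^2(X;\R)$ be a negative-definite subspace. Let $U\subset X$ be a non-empty connected open set such that every class in $V$ has a representative with compact support in $U$, and let $g_0$ be any metric on $X$. Then the space
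\[
\{\,g \mid V\subset\cH^-_g,\ \ g=g_0\text{ on }X-U\,\}
\]
is homeomorphic to $\ell^2$. In particular, it is non-empty and contractible.
\end{theorem}

One can always take $U=X$, and then the only hypothesis is the necessary one, that $V$ be negative-definite. For the spheres $E_i$, any connected neighborhood of their union will do.
\smallskip

Write $\Met(X)$ for the space of all metrics and $\Omega$ for the manifold of maximal positive-definite subspaces of $H^2(X;\R)$. The \emph{period map} is
\[
P\colon\Met(X)\to\Omega,\qquad P(g)=\cH^+_g .
\]
The conjecture that $P$ is surjective goes back to Katz \cite{Katz}. Scaduto \cite{Sc} proved that the image is always dense, and that $P$ is surjective if $b_2^+=1$; his paper also reviews earlier results obtained by symplectic methods. In \cite{SS1} it is asked in addition whether the fibers of $P$ are connected. The next theorem determines $P$ up to homeomorphism.

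\begin{theorem}\label{t:period}
There is a homeomorphism $\Met(X)\cong\Omega\times\ell^2$ under which $P$ becomes the projection to $\Omega$.
\end{theorem}

Thus every fiber of $P$ is contractible, and every metric lies on a continuous global section. As an application, take a Hermitian line bundle with $c_1^2<0$. The metrics for which it has an ASD connection are embedded in $\Met(X)$ in the same way as $\{0\}\times\ell^2$ is embedded in $\R^{b_2^+}\times\ell^2$.

\begin{remark}\label{r:critical}
The homeomorphism cannot in general be a diffeomorphism, because $P$ need not be a submersion. By \eqref{F} below, $g$ is a critical point exactly when the pointwise product $\cH^+_g\otimes\cH^-_g\to\Gamma(\Lambda^+\otimes\Lambda^-)$ has a kernel. Give $\Sigma\times T^2$ a product metric, where $\Sigma$ has genus $2$. If $a_1,a_2$ are independent holomorphic $1$-forms on $\Sigma$, and $dw$ is a non-zero one on $T^2$, then
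\[
(a_1\wedge dw)\otimes(a_2\wedge d\bar w)-(a_2\wedge dw)\otimes(a_1\wedge d\bar w)
\]
is a non-zero element of the complexified kernel.
\end{remark}

Both theorems are cases of one statement. Fix a non-empty connected open set $U\subset X$, a metric $g_0$ and an integer $n\geq 0$. Let $\cM$ be the convex set of metrics equal to $g_0$ on $X-U$. Let $\cG$ be the manifold of negative-definite $n$-planes in the image of $H^2_c(U;\R)\to H^2(X;\R)$. Put
\[
\cZ=\{(g,V)\in\cM\times\cG\mid V\subset\cH^-_g\}.
\]

\begin{theorem}\label{t:general}
There is a retraction $\cM\times\cG\to\cZ$ and a homeomorphism $\cZ\cong\cG\times\ell^2$, both commuting with the projections to $\cG$.
\end{theorem}

Theorem \ref{t:main} follows by looking at one fiber. Theorem \ref{t:period} is the case $U=X$, $n=b_2^-$, where $\cZ\cong\Met(X)$ and $V\mapsto V^\perp$ identifies $\cG$ with $\Omega$.

\section{Sketch proof of Theorem \ref{t:general}}\label{sketch}
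The proof is completed in \S\,\ref{proof}. It starts from a formula, given in \S\,\ref{formula}, which writes the equations of $\cZ$ as a power series in a deformation $\mu$ of the conformal structure. There are three further ingredients.
\smallskip

The first deals with critical points. Since the linear term of the series can degenerate, in \S\,\ref{second} we solve the equations with the quadratic term instead. We show that every scalar component of this term has infinite positive index, and that it dominates the other terms when $\mu$ is small and rapidly oscillating. This gives a retraction of a neighborhood of $\cZ$ onto $\cZ$, and a way of pushing $\cZ$ into its regular part. The use of Hessians of large index at critical points is borrowed from control theory; see \cite[Ch.\,20]{AS} and \cite{ABL}.
\smallskip

The second ingredient is global. Given closed $2$-forms $\phi_1,\dots,\phi_b$, the infimum of $\sum\|\phi_i\|^2$ over all metrics is the integral of the trace norm of the matrix $(\phi_i\wedge\phi_j)$. In \S\,\ref{cancel} we lower this integral almost to its cohomological bound, in families. We concentrate the wedge products on small cubes by an oscillating perturbation, as in convex integration \cite{Gr}. We then cancel cubes in pairs along arcs, in the spirit of the dipoles of \cite{BCL}. The resulting metrics nearly solve the problem. The forms are left untouched on a few balls, and a correction on these balls gives an exact solution. As in \cite{SS1}, this last step uses a finite-dimensional family of metrics. We conclude that families of solutions extend from spheres to disks, and hence that $\cZ$ is a fiberwise retract of $\cM\times\cG$.
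\smallskip

The third ingredient, in \S\,\ref{factor}, is a fiberwise form of Toru\'nczyk's factor theorem \cite{Tor}: such a retract becomes a trivial bundle after multiplication by $\ell^2$. Conformal rescalings show that $\cZ$ already has a factor $\ell^2$.

\section{Period formula}\label{formula}
We assume $b_2^+>0$ and $n>0$. Otherwise $\cZ=\cM\times\cG$, and only the last paragraph of \S\,\ref{proof} is needed. We write $\langle\cdot,\cdot\rangle$ for pointwise inner products, and $(\cdot,\cdot)$, $\|\cdot\|$ for the $L^2$-product and norm.

Three standard facts will be used. A metric with given volume form is the same as a rank $3$ subbundle $\Lambda^+\subset\Lambda^2$ on which the wedge product is positive \cite[\S1.1]{DK}. The Hodge decomposition of smooth forms depends continuously on the metric; in particular, $\cZ$ is closed. Finally, a non-zero harmonic form on $X$ cannot vanish to infinite order at a point \cite{AKS}. We call this \emph{unique continuation}.
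\smallskip

Fix $g$. For a section $\mu$ of $\Hom(\Lambda^+,\Lambda^-)$ of pointwise operator norm less than $1$, let $g_\mu$ be the metric with the same volume form whose SD forms are the graph of $\mu$. Every $\psi\in L^2(\Lambda^-)$ is the orthogonal sum of a harmonic form and a form $(da)^-$. Set $T\psi=(da)^+$. Since $\|(da)^+\|=\|(da)^-\|$, this defines an operator such that
\begin{equation}\label{T}
T\colon L^2(\Lambda^-)\to L^2(\Lambda^+),\qquad \|T\|\le1,\qquad d(\psi+T\psi)=0 .
\end{equation}
For $h\in\cH^+_g$ and $e\in H^2(X;\R)$, put
\begin{equation}\label{F}
F(\mu)(h,e)=-h\cdot e+(\mu h,e^-)+(\mu T\mu h,e^-)+(\mu T\mu T\mu h,e^-)+\cdots.
\end{equation}

\begin{lemma}\label{l:F}
$V\subset\cH^-_{g_\mu}$ if and only if $F(\mu)$ vanishes on $\cH^+_g\times V$.
\end{lemma}
\begin{proof}
Let $\psi=(1-T\mu)^{-1}h$. The form $\psi+\mu\psi=h+(\mu\psi+T\mu\psi)$ is closed and $g_\mu$-SD, hence smooth and harmonic. By counting dimensions, every element of $\cH^+_{g_\mu}$ arises in this way. Its cup product with $e$ is $(h,e^+)-(\mu\psi,e^-)=-F(\mu)(h,e)$.
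\end{proof}

Let $h_i$ and $e_j$ be bases of $\cH^+_g$ and $V$. Call $(g,V)\in\cZ$ \emph{regular} if the sections $h_i\otimes e_j^-$ are linearly independent over $U$. Equivalently, the differential of $F$ at $0$ maps the sections with compact support in $U$ onto $(\cH^+_g\otimes V)^*$.

If $F(\mu)=0$ and the differential at $\mu$ is onto in this sense, then $(g_\mu,V)$ is regular. Indeed, by the proof of Lemma \ref{l:F}, the maps $F$ based at $g$ and at $g_\mu$ both express the cup product on $\cH^+_{g'}\times V$, for varying $g'$, in two trivializations. Transversality to zero does not depend on the trivialization.

\section{A second-variation argument}\label{second}
This section proves the following.

\begin{proposition}\label{p:local}
There is an open neighborhood $\cN$ of $\cZ\times\{0\}$ in $\cM\times\cG\times[0,1]$ and a continuous map $R\colon\cN\to\cM$ such that:
\begin{enumerate}[label=(\alph*)]
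\item $(R(g,V,t),V)$ lies in $\cZ$, and it is regular if $t>0$;
\item $R(g,V,0)=g$ if $(g,V)\in\cZ$.
\end{enumerate}
\end{proposition}

We first study the quadratic term of \eqref{F} on flat $\R^4$. For a covector $\xi$, define $q(\xi)\colon\Lambda^-\to\Lambda^+$ by $q(\xi)\omega=2(\xi\wedge\iota_\xi\omega)^+$. This map is $|\xi|^2$ times an isometry. The quadratic polynomial $q$ is $SO(4)$-equivariant, so the constant $\Delta q$ is an invariant map $\Lambda^-\to\Lambda^+$ and therefore vanishes.

Let $T_0$ be the Fourier multiplier $q(\xi)/|\xi|^2$. For $\psi\in L^2(\Lambda^-)$, the form $\psi+T_0\psi$ is closed. This characterizes $T_0\psi$ in $L^2(\Lambda^+)$, since $\R^4$ has no $L^2$ harmonic forms. The convolution kernel of $T_0$ is $K=q(-i\partial)(4\pi^2|z|^2)^{-1}$. Away from the origin,
\[
K(z)=-2\pi^{-2}\,q(z)\,|z|^{-6},
\]
and $K\omega$ is a closed, nowhere zero SD form for each constant $\omega\ne0$. Such a form is non-degenerate. Hence, for a function $f$ on $\R^4-\{0\}$,
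\begin{equation}\label{rigid}
d(fK\omega)=0\ \Longrightarrow\ f\text{ is constant}.
\end{equation}

Let $\cS$ be the space of Schwartz maps $\nu\colon\R^4\to\Hom(\Lambda^+,\Lambda^-)$ whose Fourier transform has compact support in $\R^4-\{0\}$. All moments of such a $\nu$ vanish. Fix $m$, and let $\cP^\pm$ be the spaces of closed SD and ASD forms with polynomial coefficients of degree at most $m$. Define a quadratic map
\[
Q\colon\cS\to(\cP^+\otimes\cP^-)^*,\qquad Q(\nu)(u\otimes v)=(T_0(\nu u),\nu^*v).
\]

\begin{lemma}\label{l:index}
For every non-zero $c\in\cP^+\otimes\cP^-$, the quadratic form $Q_c(\nu)=Q(\nu)(c)$ is positive-definite on subspaces of $\cS$ of arbitrarily large dimension.
\end{lemma}
\begin{proof}
Write $c=\sum u_i\otimes v_i$ and $C(x,y)=\sum u_i(y)\langle v_i(x),\cdot\rangle$. This is a non-zero polynomial with values in $\Hom(\Lambda^-,\Lambda^+)$. Expand
\[
C(x,x+z)=\sum_{k\ge l}C_k(x;z),\qquad C_l\ne0,
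\]
with $C_k$ homogeneous of degree $k$ in $z$. Define distributions $\kappa_k(x;\cdot)$, with values in the endomorphisms of $\Hom(\Lambda^+,\Lambda^-)$, by
\[
\langle\kappa_k(x;z)M',M\rangle=\tr\big(M\,K(z)\,M'\,C_k(x;-z)\big).
\]
Let $a_k(x,\xi)$ be the Fourier transform of $\kappa_k$ in $z$. It is polynomial in $x$, and for $\xi\neq0$ it is smooth and homogeneous of degree $-k$. We have $Q_c(\nu)=(A\nu,\nu)$, where $A$ is the operator with symbol $\sum_k a_k$.

Choose $x_0$ such that $u=C_l(x_0;\cdot)\neq0$, and write $\kappa=\kappa_l(x_0;\cdot)$ and $a=a_l(x_0,\cdot)$. For each $\omega\in\Lambda^-$, the SD form $u\omega$ is closed. In particular, the entries of $u$ are harmonic. We claim that $a(\xi)+a(\xi)^*$ has a positive eigenvalue for some $\xi\ne0$.
\smallskip

First, the integral of $\tr a$ over the unit sphere is zero. To see this, note that it is an $SO(4)$-invariant linear function of $u$. So we may replace $u$ by its average $\bar u$ over the subgroup $SU(2)$ that acts trivially on $\Lambda^-$. This subgroup is transitive on spheres, so $K^{-1}\bar u=|z|^{l+4}N$ for a constant $N\in\End\Lambda^-$. Each $\bar u\omega$ is closed, and \eqref{rigid} gives $N=0$.

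If the claim fails, it follows that $a+a^*=0$ away from the origin. Then $\kappa(z)+\kappa(-z)^{\mathsf T}$ is a polynomial. For $z\ne0$ it equals $|z|^{-6}p(z)$, where the entries of $p$ are sums of products of a quadratic polynomial and a harmonic one. So $\Delta^3p=0$, and $p$ is divisible by $|z|^6$. For the inner product $p_1(\partial)p_2|_{z=0}$ on polynomials, multiplication by $|z|^6$ is adjoint to $\Delta^3$, up to sign. Hence $p=0$, that is,
\[
K(z)\,M\,u(-z)+u(z)\,M\,K(z)=0\qquad\text{for all $M$ and all $z\neq0$.}
\]
In terms of $w=uK^{-1}$, this reads $wN=(-1)^{l+1}Nw$ for all $N\in\End\Lambda^+$. Thus $w$ is a scalar function, and by \eqref{rigid} it is constant. But $w$ is homogeneous of degree $l+4$, so $u=0$. This contradiction proves the claim.
\smallskip

We can therefore choose $\xi\ne0$ and a complex $M$ such that the polynomial $b(x)=\re\langle a_l(x,\xi)M,M\rangle$ is positive at $x_0$. Let $f$ be a real Schwartz function with compactly supported Fourier transform. For large $\tau$, the map $\nu=f\re(e^{i\tau\xi\cdot x}M)$ lies in $\cS$, and
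\[
\lim_{\tau\to\infty}\tau^lQ_c(\nu)=\frac12\int b\,f^2 .
\]
The right-hand side is positive-definite on smooth functions supported near $x_0$. Since the admissible $f$ are dense in the Schwartz space, it is also positive-definite on spaces of admissible $f$ of any finite dimension. The lemma follows.
\end{proof}

The next lemma is a version of the existence of regular zeros for quadratic maps of large index; compare \cite[Ch.\,20]{AS}.

\begin{lemma}\label{l:zero}
There is a finite-dimensional subspace $W\subset\cS$ and $\nu_*\in W$ such that $Q(\nu_*)=0$ and the differential of $Q|_W$ at $\nu_*$ is onto.
\end{lemma}
\begin{proof}
Identify the target of $Q$ with $\R^d$. For a subspace $S\subset\cS$ of finite codimension, let $C_S$ be the closure of $Q(S)$, and let $C=\bigcap_S C_S$. The vectors orthogonal to a given one, with respect to the polarization of $Q$, form a subspace of finite codimension. Hence $C_S+C\subset C_S$. In particular, $C$ is a closed convex cone, and each $C_S$ is invariant under translations by the subspace $L=C\cap(-C)$.

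Suppose $C\ne\R^d$. The cone $C/L$ contains no line, so some non-zero functional $c$ on $\R^d/L$ is negative on its non-zero elements. By compactness of the unit sphere, the same holds for $C_S/L$ for some $S$. Then $Q_c\le0$ on $S$, contrary to Lemma \ref{l:index}.

So $C=\R^d$. We can thus choose, one after another, mutually orthogonal $\nu^0,\dots,\nu^d$ such that the $Q(\nu^i)$ span a simplex with $0$ in its interior. Write $\sum t_i^2Q(\nu^i)=0$ with $t_i>0$. Take $\nu_*=\sum t_i\nu^i$, and let $W$ be the span of the $\nu^i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
We first construct $R$ near one point $(g_*,V_*,0)$ of $\cZ\times\{0\}$.
\smallskip

\emph{Step 1: rescaling.} Fix $p\in U$. For $(g,V)$ near $(g_*,V_*)$, choose continuously the following data: bases $h_i$ of $\cH^+_g$ and $e_j$ of $V$; oriented coordinates $x\in\R^4$ on a neighborhood of $p$ in $U$, centered at $p$ and orthonormal at $p$; and an orthonormal coframe equal to $dx$ at $p$. The coframe turns SD and ASD forms into vector-valued functions of $x$.

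The forms $e_j^-$ are independent, because $V$ is negative-definite. By unique continuation there is an $m$ such that, for $(g,V)$ near $(g_*,V_*)$, the $m$-jets at $p$ of the $h_i$ are independent, and so are those of the $e_j^-$. Take $W$ and $\nu_*$ from Lemma \ref{l:zero} for this $m$.

Fix an inner product on polynomials. For $0<r<1$, the Gram--Schmidt process gives bases $h_i^r$ of $\cH^+_g$ and $e_j^r$ of $V$ such that the degree $m$ Taylor polynomials of the functions $h^r_i(rx)$ are orthonormal, and likewise those of $(e_j^r)^-(rx)$. The coefficients of the new bases in terms of the old ones are $O(r^{-m})$. So these functions differ from their Taylor polynomials by $O(r|x|^{m+1})$ for $|x|\le1/r$.

Let $\chi$ be a cut-off function supported in $\{|x|<1\}$ and equal to $1$ near $0$. For $\nu\in W$, put $\nu_r(x)=\chi(x)\nu(x/r)$. We claim that every sequence $(g,V,r)\to(g_*,V_*,0)$ has a subsequence along which
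\begin{equation}\label{limit}
r^{-4}\big(\nu_rT\nu_rh_i^r,(e_j^r)^-\big)\to Q(\nu)(u_i\otimes v_j)\qquad\text{for all }\nu\in W,
\end{equation}
for some orthonormal systems $u_i\in\cP^+$ and $v_j\in\cP^-$.

Indeed, we may assume that the Taylor polynomials converge to some $u_i$ and $v_j$. Pull back the metric and all $2$-forms by $x\mapsto rx$, and multiply them by $r^{-2}$. The metrics converge locally to the flat one. The forms $h_i^r$ and $(e_j^r)^-$ converge locally uniformly to $u_i$ and $v_j$, which are therefore closed. By dominated convergence, $\nu_rh_i^r\to\nu u_i$ and $\nu_r^*(e_j^r)^-\to\nu^*v_j$ in $L^2(\R^4)$. By \eqref{T}, the rescaled forms $T\nu_rh^r_i$ are bounded in $L^2$ on $\{|x|<1/r\}$, and any weak limit $\psi$ is an SD form with $\psi+\nu u_i$ closed. Thus $\psi=T_0(\nu u_i)$, and \eqref{limit} follows.
\smallskip

\emph{Step 2: choice of scale and amplitude.} Let $w$ be the norm of the matrix $(h_i\cdot e_j)$. It vanishes exactly on $\cZ$. Set
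\[
r=t+\frac1{\log(1/w)},
\]
where the second term is $0$ if $w=0$. When $r=0$, define $R(g,V,t)=g$.

Suppose $r>0$, so that $w\le e^{-1/r}$. Let $\lambda$ be the norm of the linear map sending $\nu\in W$ to the matrix with entries $(\nu_rh_i,e_j^-)$. These entries have the form $r^4\int\langle\nu(x),f(rx)\rangle\,dx$, with $f$ smooth and compactly supported. Since the moments of $\nu$ vanish, Taylor's formula gives $\lambda=O(r^N)$ for every $N$. Hence the number $a=\sqrt\lambda+e^{-1/(3r)}$ satisfies
\begin{equation}\label{fast}
a=O(r^N)\quad\text{for every $N$, uniformly for $(g,V)$ in a compact set.}
\end{equation}
Define a matrix-valued function on a fixed ball about $\nu_*$ in $W$ by
\[
\Psi(\nu)_{ij}=a^{-2}r^{-4}F(a\nu_r)(h_i^r,e_j^r).
\]
By \eqref{F}, its quadratic term is the left-hand side of \eqref{limit}. The constant, linear and higher terms together have $C^2$-norm
\[
O\big(r^{-2m-4}(wa^{-2}+\lambda a^{-1}+a)\big)=O(r^{-2m-4}a).
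\]

Now let $(g,V,t)\to(g_*,V_*,0)$ along any sequence with $r>0$. By \eqref{limit}, \eqref{fast} and Lemma \ref{l:zero}, $\Psi$ stays bounded in $C^2$, $\Psi(\nu_*)\to0$, and $DD^*$ stays bounded below, where $D=d\Psi(\nu_*)$. The inverse function theorem then gives $\delta>0$ and a neighborhood of $(g_*,V_*,0)$ on which, wherever $r>0$, the map $y\mapsto\Psi(\nu_*+D^*y)$ has a unique zero with $|y|<\delta$. This zero is non-degenerate and depends continuously on $(g,V,t)$. Define
\[
R(g,V,t)=g_\mu,\qquad \mu=a\,(\nu_*+D^*y)_r .
\]
By \S\,\ref{formula}, $(g_\mu,V)$ is a regular point of $\cZ$. The $C^k$-norm of $\mu$ is $O(ar^{-k})$. By \eqref{fast}, it tends to zero along every convergent sequence $(g,V,t)$ with $r\to0$. So $R$ is also continuous at the points where $r=0$.
\smallskip

\emph{Step 3: patching.} Cover $\cZ$ by a countable, locally finite family of open sets $O_k\subset\cM\times\cG$ such that a map $R_k$ with properties (a), (b) is defined on $O_k\times[0,t_k)$. Choose continuous $[0,1]$-valued functions $\chi_k,\chi'_k$ supported in $O_k$, such that $\chi_k=1$ wherever $\chi_k'>0$, and $\sum\chi'_k>0$ on $\cZ$. For $z=(g,V)$, put $g^0=g$ and
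\[
g^k=(1-\chi_k(z))\,g^{k-1}+\chi_k(z)\,R_k\big(g^{k-1},V,t\chi_k'(z)\big),
\]
with $g^k=g^{k-1}$ if $\chi_k(z)=0$. At a point of $\cZ\times\{0\}$, all $g^k$ equal $g$. Near such a point only finitely many steps occur, so they are all defined and continuous. A step with $\chi'_k(z)>0$ produces a point of $\cZ$, regular if $t>0$. A later step with $\chi'_k(z)=0$ leaves that point unchanged. So the eventual value of $g^k$ is the required $R(g,V,t)$.
\end{proof}

\section{A cancellation argument}\label{cancel}
In this section, $\phi=(\phi_1,\dots,\phi_b)$ is an $\R^b$-valued $2$-form on $X$, and $\phi^2$ is the symmetric matrix $(\phi_i\wedge\phi_j)$. For a symmetric matrix $G$, let $|G|$ be its trace norm, the sum of the absolute values of the eigenvalues. For $Y\subset X$, define the \emph{energy} and the \emph{defect}:
\[
\cE_Y(\phi)=\int_Y|\phi^2|,\qquad \cD_Y(\phi)=\cE_Y(\phi)-\Big|\int_Y\phi^2\Big|\ \ge 0.
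\]
Both are continuous in the $L^2$-topology. For open $Y$, let $\cB_Y$ be the space of forms $d\eta$, where $\eta$ is a smooth $\R^b$-valued $1$-form with compact support in $Y$.

\begin{proposition}\label{p:defect}
Let $Y\subset X$ be open and connected. Let $\phi_s$, $s\in D^k$, be a $C^\infty$-continuous family of smooth closed forms with $\cD_Y(\phi_s)=0$ for $s\in\partial D^k$. For every $\eps>0$, there is a continuous map $s\mapsto\gamma_s$ into a finite-dimensional subspace of $\cB_Y$, zero on $\partial D^k$, such that $\cD_Y(\phi_s+\gamma_s)<\eps$ for all $s$.
\end{proposition}

The energy is related to metrics by the following pointwise statement.

\begin{lemma}\label{l:metric}
Let $g$ be an inner product on oriented $\R^4$, and use its volume form to identify $4$-forms with numbers. For $\phi\in\Lambda^2\otimes\R^b$ and $\delta>0$, there is an inner product $g'$ with the same volume form, depending smoothly on $(g,\phi)$, such that
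\[
\sum_i|\phi_i|^2_{g'}\le|\phi^2|+o(1)\qquad\text{as }\delta\to0,
\]
uniformly for $(g,\phi)$ in a compact set. If each $\phi_i$ is SD or ASD for $g$, then $g'=g$.
\end{lemma}
\begin{proof}
Define $S\in\End\Lambda^2$ by $S\omega=\sum_i(\omega\wedge\phi_i)\phi_i+\delta\star_g\omega$. The form $S\omega\wedge\omega'$ is symmetric and positive-definite. So $S$ has an eigenbasis $\omega_a$, with eigenvalues $s_a\ne0$, which is orthogonal for the wedge product and satisfies $\omega_a\wedge\omega_a=\operatorname{sign}s_a$. Let the SD forms of $g'$ be the sum of the positive eigenspaces. Then the $\omega_a$ are $g'$-orthonormal, and
\[
\sum_i|\phi_i|_{g'}^2=\sum_{i,a}(\omega_a\wedge\phi_i)^2\le\sum_aS\omega_a\wedge\omega_a=\sum_a|s_a|.
\]
For $\delta=0$, the non-zero eigenvalues of $S$ are those of $\phi^2$, which gives the estimate. If each $\phi_i$ is SD or ASD, then $S$ preserves $\Lambda_g^\pm$ and has sign $\pm$ there.
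\end{proof}

Let $\phi$ be smooth and closed. A \emph{deformation of $\phi$ in $Y$} is an $L^2$-continuous path $\phi^t$, $t\in[0,1]$, starting at $\phi$, with $\phi^t-\phi$ in the $L^2$-closure of $\cB_Y$. By Stokes' theorem, it preserves the integral of the matrix of wedge products over $Y$. Its \emph{height} is $\max_t\cE_Y(\phi^t)-\cE_Y(\phi)$. Its \emph{gain} is the initial energy minus the final energy. With an arbitrarily small change of height and gain, any deformation can be replaced by a piecewise linear path in $\phi+\cB_Y$.
\smallskip

Write $dx^{ab}=dx_a\wedge dx_b$ for $0\le a,b\le3$, and let $u,v\in\R^b$. A \emph{crossing of type $(u,v)$} is a cube $[0,1]^4$ in an oriented chart, near which
\[
\phi=u\,dx^{01}+v\,dx^{23}.
\]
Its \emph{weight} is the integral of $\phi^2$ over the cube, $G=u\otimes v+v\otimes u$. Its energy is $|G|=2|u||v|$.

We shall use the disk theorem \cite{Pal}: two orientation-preserving embeddings of a finite disjoint union of closed $4$-disks into a connected oriented $4$-manifold differ by a compactly supported isotopy. Also, finitely many disjoint cubes in such a manifold can be joined by disjoint arcs in any pattern. So if the cubes are divided into groups, the groups lie in disjoint connected open sets.

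\begin{lemma}\label{l:laminate}
On a bounded open set $Y\subset\R^4$, consider the constant form
\[
\psi=(u_1dx^{01}+v_1dx^{23})+(u_2dx^{02}+v_2dx^{31})+(u_3dx^{03}+v_3dx^{12}),
\]
and put $G_i=u_i\otimes v_i+v_i\otimes u_i$. For every $\eps>0$, there is a path in $\psi+\cB_Y$, starting at $\psi$, along which $\cE_Y\le\vol(Y)\sum|G_i|+\eps$. Its final form has $3M$ disjoint crossings, $M$ of each type $\theta^2N^{-2}(u_i,v_i)$, where $M,N$ are integers, $0<\theta<1$, and
\[
\vol(Y)-\eps\le\theta^4MN^{-4}\le MN^{-4}\le\vol(Y).
\]
\end{lemma}
\begin{proof}
Take $\theta$ close to $1$, and let $I_j$, $j=1,2,3$, be the closed interval of length $\theta/3$ centered at $(2j-1)/6$. Choose smooth $1$-periodic functions $0\le p_i\le3$ of mean $1$, with $p_i=3\delta_{ij}$ near $I_j$. Obtain $\psi_N$ from $\psi$ by multiplying each $dx^{ab}$ in the $i$-th bracket by $p_i(Nx_a)p_i(Nx_b)$. The form $\psi_N-\psi$ is closed and periodic with mean zero, so it equals $d\eta_N$ with $\eta_N=O(1/N)$.

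Let $0\leq\zeta\leq1$ be a cut-off function in $Y$, equal to $1$ on an open set $Y'$ of almost full measure. The path is $\psi+t\,d(\zeta\eta_N)$. For large $N$, these forms have a bound independent of $\zeta$, and the $M$ period cells contained in $Y'$ fill almost all of $Y$. So the energy outside these cells is small. On each cell, the matrix of wedge products is $\sum f_if_i'G_i$, where $f_i,f_i'\ge0$ have mean $1$ and depend on complementary pairs of variables. This gives the energy bound. At $t=1$, the translate of $N^{-1}I_i^4$ in each cell is a crossing of the $i$-th type.
\end{proof}

In the next three lemmas, $\phi$ is smooth and closed, $Y\subset X$ is open and connected, and $\eps>0$ is arbitrary. In their proofs, a small quantity is one that can be made as small as we wish.

\begin{lemma}\label{l:mirror}
Suppose $Y$ contains disjoint crossings $C,C'$ of types $(u,v)$ and $(-u,v)$, with weights $\pm G$. Then there is a deformation in $Y$ of height at most $2|G|+\eps$ and gain at least $2|G|-\eps$.
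\end{lemma}
\begin{proof}
By the disk theorem, there is a chart $\R^4\to Y$ in which the coordinates of the two crossings are translates of the standard ones, with $C=[1,2]\times[0,1]^3$ and $C'=[-2,-1]\times[0,1]^3$. Let $\sigma$ be the reflection $x_0\mapsto-x_0$. Then $\sigma^*\phi=\phi$ near $C\cup C'$. So $\frac12(\sigma^*\phi-\phi)=d\eta$ on $\R^4$, where we can take $\eta=0$ near $C\cup C'$.

Let $I$ be the segment of the $x_0$-axis joining the cubes. Let $\chi_r$ equal $1$ within distance $r$ of $I$ and $0$ beyond distance $2r$, with $d\chi_r=O(1/r)$. Its support has volume $O(r^3)$, so $\|d(\chi_r\eta)\|^2=O(r)$. After adding the small form $d(\chi_r\eta)$ along a linear path, we may assume that $\sigma^*\phi=\phi$ on a connected $\sigma$-invariant neighborhood $O$ of $C\cup I\cup C'$. Shrink $O$ so that the energy of $O-(C\cup C')$ is small.

Let $O_+=O\cap\{x_0>0\}$. Choose an isotopy $\Phi_t$, compactly supported in $O$, such that $\Phi_1(O_+)$ misses $C\cup C'$. Let $\pi(x)=(|x_0|,x_1,x_2,x_3)$, and set $\phi^t=\pi^*\Phi_t^*\phi$ on $O$ and $\phi^t=\phi$ elsewhere. We have $\pi^*\phi=\phi$ on $O$, and $\Phi_t^*\phi-\phi=d\eta_t$ with $\eta_t$ compactly supported in $O$. As $\pi$ is Lipschitz, $\phi^t-\phi=d(\pi^*\eta_t)$, and mollification shows that $\phi^t$ is a deformation. Finally,
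\[
\cE_O(\phi^t)=2\,\cE_{\Phi_t(O_+)}(\phi).
\]
This is at most $2\cE_O(\phi)$ for all $t$, and it is small for $t=1$.
\end{proof}

\begin{lemma}\label{l:merge}
Suppose $Y$ contains two disjoint crossings of weights $G,G'$, and put $S=|G|+|G'|$. Then there is a deformation in $Y$ of height at most $4S+\eps$ and gain at least $S-|G+G'|-\eps$.
\end{lemma}
\begin{proof}
Let the types be $(u,v)$ and $(u',v')$. The constant form
\[
\psi=u\,dx^{01}+v\,dx^{23}+u'dx^{02}+v'dx^{31}
\]
has $\psi^2=G+G'$. By cutting off a local primitive, we make $\phi$ vanish on a tiny ball $B\subset Y$ disjoint from the crossings. This is an $L^2$-small change.

Let $B_1\subset\R^4$ be the open round ball of volume $1$, regarded as the equatorial ball of a sphere $S^4$. Take a smooth map $B\to S^4$ which sends a smaller open ball diffeomorphically onto the complement of a point of the equator, and the rest of $B$ to that point. Composing with the orthogonal projection, we get $f\colon B\to\overline B_1$. It maps two disjoint open sets $B^\pm$ diffeomorphically onto $B_1$, preserving and reversing the orientation respectively, and its Jacobian vanishes elsewhere. As $f$ is constant near $\partial B$, we have $f^*\psi\in\cB_Y$. Add $tf^*\psi$, $0\le t\le1$, to $\phi$. This raises the energy by $2|G+G'|\le2S$.

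Next apply Lemma \ref{l:laminate} on $B^-\cong B_1$. Up to a small error, the energy exceeds its original value by at most $|G+G'|+S$ during this step. Because the orientation is reversed, we obtain $M\le N^4$ crossings of each of the types $\theta^2N^{-2}(-u,v)$ and $\theta^2N^{-2}(-u',v')$.

Divide each of the two given crossings into $N^4$ equal cubes, and shrink these by the factor $\theta$. They become crossings of types $\theta^2N^{-2}(u,v)$ and $\theta^2N^{-2}(u',v')$. Pair the $2M$ crossings in $B^-$ with cubes of the matching types, and apply Lemma \ref{l:mirror} to the pairs, in disjoint connected open sets. Up to small errors, this step has height at most $2S$ and gain at least $2S$. Adding up the three steps proves the lemma.
\end{proof}

\begin{lemma}\label{l:descent}
There is a deformation of $\phi$ in $Y$, of height less than $\eps$, whose final form has $\cD_Y<\eps$.
\end{lemma}
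\begin{proof}
It suffices to find, for each $0<\delta<1$, a constant $c>0$ with the following property: if $\cD_Y(\phi)\ge\delta\,\cE_Y(\phi)>0$, then $\phi$ has deformations of arbitrarily small height with gain at least $c\,\cE_Y(\phi)$. Indeed, we can then smooth the final form and repeat. The energy decays geometrically as long as $\cD_Y\ge\delta\,\cE_Y$. Since $\cD_Y\le\cE_Y$, after finitely many steps the defect is at most $\delta$ times the original energy.
\smallskip

First we make $\phi$ constant on finitely many disjoint coordinate cubes filling almost all of $Y$. On a cube of side $r$, the form $\phi$ differs from its central value by $d\eta$ with $\eta=O(r^2)$. Cutting off $\eta$ in a thin boundary layer of fixed relative width, we achieve this by a change of size $O(r)$.

On each cube, use oriented linear coordinates that are orthonormal for the inner product $g'$ of Lemma \ref{l:metric}. In the notation of Lemma \ref{l:laminate},
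\[
|\phi^2|\le\sum|G_i|\le\sum(|u_i|^2+|v_i|^2),
\]
and the last sum exceeds $|\phi^2|$ by a small amount. So that lemma gives a deformation of small height, after which all but a small amount of the energy lies in disjoint crossings. From now on, $G_1,G_2,\dots$ denote the non-zero weights of these crossings. The number $S=\sum|G_k|$ is close to $\cE_Y(\phi)$, and $\sum G_k$ is close to $\int_Y\phi^2$. Setting $\lambda_k=|G_k|/S$ and $\hat G_k=G_k/|G_k|$, we may assume that
\begin{equation}\label{bary}
\Big|\sum\lambda_k\hat G_k\Big|\le1-\delta/2 .
\end{equation}

Fix a large integer $L$. Cut the $k$-th crossing in the $x_0$-direction into slabs, taking $2L$ slabs of width $\lambda_l/(2L)$ for each $l$. Such a slab is a crossing of weight $S\lambda_k\lambda_l\hat G_k/(2L)$. For each ordered pair $(k,l)$, form $L$ pairs, each consisting of one of these slabs and one with the roles of $k$ and $l$ exchanged. This uses every slab once. Shrink the slabs slightly, enclose the pairs in disjoint connected open sets, and apply Lemma \ref{l:merge} to one pair after another. Up to small errors, the height is at most $4S/L$ and the gain is at least
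\[
\frac S2\sum_{k,l}\lambda_k\lambda_l\big(2-|\hat G_k+\hat G_l|\big).
\]

It remains to bound this sum from below in terms of $\delta$ and $b$. The probability measures on the sphere $\{|G|=1\}$ form a compact space. In view of \eqref{bary}, it is enough to show that a measure with $\iint(2-|G+G'|)=0$ has barycenter of norm $1$. For $G,G'$ in its support, $|G+G'|=2$. So there is a symmetric $J$ of operator norm $1$ with $\tr JG=\tr JG'=1$. Such a $J$ equals $+1$ on the positive eigenspaces of $G,G'$ and $-1$ on the negative ones. Hence all positive eigenspaces of matrices in the support are orthogonal to all negative ones. A single $J$ then satisfies $\tr JG=1$ on the whole support, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:defect}]
Let $\delta$ be the infimum of $\max_s\cD_Y(\phi_s+\gamma_s)$ over all families $\gamma_s$ of the kind allowed, and suppose $\delta>0$. Given $\eps>0$, choose $\psi_s=\phi_s+\gamma_s$ with $\cD_Y(\psi_s)<\delta+\eps$ for all $s$.

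There are disjoint connected open sets $Y_0,\dots,Y_k\subset Y$ such that
\[
\cD_{Y_j}(\psi_s)\ge\frac{\cD_Y(\psi_s)}{k+1}-\eps\qquad\text{for all $j$ and $s$.}
\]
To find them, fill almost all of $Y$ with finitely many coordinate cubes, so small that every $\psi_s$ is almost constant on each. Cut each cube into $k+1$ equal slabs, shrink them slightly, and join all the $j$-th slabs by thin tubes.

The set $A=\{s\mid\cD_Y(\psi_s)\ge\delta/2\}$ is compact and misses $\partial D^k$. For $s\in A$ and each $j$, Lemma \ref{l:descent} gives a piecewise linear path $\gamma^{s,j}(t)$ in $\cB_{Y_j}$, starting at $0$, such that the deformation $\psi_s+\gamma^{s,j}(t)$ has
\[
\text{height}<\eps,\qquad\text{gain}>\frac{\delta}{2(k+1)}-2\eps .
\]
The same inequalities hold for $\psi_{s'}+\gamma^{s,j}(t)$, for all $j$ and all $s'$ in a neighborhood $N_s$ of $s$ in the interior of $D^k$.

Since $D^k$ has dimension $k$, we can cover $A$ by finitely many open sets $O_i\subset N_{s_i}$, with labels $j_i\in\{0,\dots,k\}$, so that sets with the same label are disjoint. (Take open stars of vertices in the barycentric subdivision of a fine triangulation.) Choose continuous $t_i\colon D^k\to[0,1]$ supported in $O_i$, with $\max_it_i=1$ on $A$. Put
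\[
\psi'_s=\psi_s+\sum_i\gamma^{s_i,j_i}(t_i(s)).
\]
For each $s$, the non-zero terms are supported in different sets $Y_j$, so their effects on the defect add. Therefore
\[
\cD_Y(\psi_s')\le\delta-\frac\delta{2(k+1)}+(k+3)\eps\quad\text{on }A,\qquad
\cD_Y(\psi_s')\le\frac\delta2+(k+1)\eps\quad\text{off }A.
\]
For small $\eps$, this contradicts the definition of $\delta$.
\end{proof}

\section{A factor lemma}\label{factor}
For a Banach space $H$, let $c_0(H)$ be the space of sequences in $H$ tending to zero, with the supremum norm. When $B$ is a point, the following lemma is a form of Toru\'nczyk's factor theorem \cite{Tor}. We adapt his method of changing coordinates in a space of sequences.

\begin{lemma}\label{l:factor}
Let $B$ be a metric space, and let $r\colon B\times H\to Z$ be a retraction onto a subset $Z\subset B\times H$, commuting with the projection to $B$. Then $Z\times c_0(H)$ and $B\times H\times c_0(H)$ are homeomorphic over $B$.
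\end{lemma}
\begin{proof}
Give $B\times H$ the sum metric. For points $p,q$ in the same fiber, $q-p\in H$ is defined. Choose positive $1$-Lipschitz functions $\eps_k$ on $B\times H$ with $\eps_0=1$, $\eps_{k+1}\le\eps_k/3$, and
\[
\|q-p\|\le\eps_{k+1}(p)\ \Longrightarrow\ \|rq-rp\|\le\eps_k(rp).
\]
This is possible by induction. By continuity of $r$, the supremum $\bar\eps(p)\le\eps_k(p)/3$ of the admissible radii at $p$ is locally bounded away from zero, and we take $\eps_{k+1}(p)=\frac12\inf_{p'}(\bar\eps(p')+\dist(p,p'))$.

Let $\lambda_p$ be the homeomorphism of $[0,\infty)$ that sends $\eps_k(p)$ to $2^{-k}$, is linear in between, and is the identity on $[1,\infty)$. Define
\[
\rho(p,q)=\lambda_p(\|q-p\|)\ge\|q-p\|,\qquad\theta(p,q)=\rho(p,q)\frac{q-p}{\|q-p\|},\qquad\theta(p,p)=0.
\]
Then $\theta(p,\cdot)$ is a bijection from the fiber of $p$ onto $H$. Both it and its inverse are jointly continuous in $p$ and the argument. For $0<\delta\le1/2$ we have:
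\begin{enumerate}[label=(\roman*)]
\item if $\rho(p,q)\le\delta$, then $\rho(rp,rq)\le4\delta$;
\item if $\rho(p,q)\le\delta$ and $\rho(p,q')\le\delta$, then $\rho(q,q')\le4\delta$;
\item if $\rho(p_j,p_{j+1})\le2^{-j}\delta$ for all $j\ge0$, then $p_j$ converges and $\rho(p_0,\lim p_j)\le4\delta$.
\end{enumerate}
To check this, take $k$ with $2^{-k-2}<\delta\le2^{-k-1}$. Then (i) is the choice of $\eps_{k+1}$. For (ii), note that $\|q'-q\|\le\frac23\eps_k(p)\le\eps_k(q)$. For (iii), put $e=\eps_k(p_0)$. By induction, $\|p_j-p_0\|\le e$, so $\eps_k(p_j)\le2e$ and $\|p_{j+1}-p_j\|\le2e/3^{j+1}$; these bounds sum to $e$.
\smallskip

For a sequence $a_0,a_1,\dots$ in one fiber, and a point $x\in Z$ in that fiber, put
\[
\xi_j=2^j\theta(x,a_j)\quad(j\ge0),\qquad\eta_j=2^j\theta(ra_{j-1},a_j)\quad(j\ge1).
\]
The sequence is determined by $(x,\xi)$, and also, recursively, by $(a_0,\eta)$. Either set of data can be prescribed freely.

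Let $\delta\le1/32$ and $N\geq1$. If $\|\xi_j\|\le\delta$ for $j\ge N$, then $a_j\to x$, and (i), (ii) give $\|\eta_j\|\le32\delta$ for $j>N$. Conversely, suppose $\|\eta_j\|\le\delta$ for $j\ge N$, and let $x_j=ra_{j-1}$. By (i), $\rho(x_j,x_{j+1})\le4\delta2^{-j}$. By (iii), $x_j$ converges to some $x\in Z$, with $\rho(x_j,x)\le16\delta2^{-j}$. For this $x$, (ii) gives $\|\xi_j\|\le64\delta$ for $j\ge N$.

Hence $(x,\xi)\mapsto(a_0,\eta)$ is a bijection $Z\times c_0(H)\to B\times H\times c_0(H)$ over $B$. A sequence in $c_0(H)$ converges if and only if it converges in each coordinate and has uniformly small tails. By the estimates above, the condition on tails passes from $\xi$ to $\eta$ and back. Each $a_j$, and so each $\eta_j$, is continuous in $(x,\xi)$. In the other direction, each $a_j$ is continuous in $(a_0,\eta)$, and $a_j\to x$ uniformly along any convergent sequence of data $(a_0,\eta)$. So $x$ and each $\xi_j$ are continuous as well. Thus the bijection is a homeomorphism.
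\end{proof}

\section{Proof of Theorem \ref{t:general}}\label{proof}
We begin with finite-dimensional families.

\begin{lemma}\label{l:disk}
Let $k\ge0$, and let $V_s\in\cG$, $s\in D^k$, be a continuous family. Every continuous family $g_s$, $s\in\partial D^k$, with $(g_s,V_s)\in\cZ$ extends to such a family over $D^k$.
\end{lemma}
\begin{proof}
Extend $g_s$ to a family in $\cM$ by convexity. On a thin collar of the boundary, replace it by $R(g_s,V_s,1-|s|)$ from Proposition \ref{p:local}, and extend inward again. After passing to a slightly smaller disk, we may assume that $g_s\in\cM$ is defined on $D^k$, and that $(g_s,V_s)$ is a regular point of $\cZ$ for $s$ in a closed collar $A$ of $\partial D^k$. Choose a continuous $\lambda\colon D^k\to[0,1]$ equal to $1$ on $\partial D^k$ and to $0$ off $A$. For $k=0$, take $A=\emptyset$ and $\lambda=0$. All forms below depend continuously on $s$, which we omit from the notation.
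\smallskip

\emph{Step 1: a family of closed forms.} Choose bases $h_i$ of $\cH^+_g$ and $e_j$ of $V$, with $e_j\cdot e_l=-\delta_{jl}$. By compactness of $A$, there are distinct points $p_1,\dots,p_N\in U$ such that, for $s\in A$, the restrictions of the $h_i\otimes e_j^-$ to $\{p_{n+1},\dots,p_N\}$ are independent. By unique continuation, there is $0<\kappa<1$ such that the matrix $\int_{X-U}\langle e_j^-,e_l^-\rangle$ is at most $1-\kappa$ for $s\in A$. Let $B\subset U$ be a union of disjoint closed balls $B_l$ about the $p_l$, so small that $\sum_j\int_B|e_j^-|^2\le\kappa$ for all $s$. The open set $Y=U-B$ is connected.

By the Poincar\'e lemma, $e_j$ has a representative $\vartheta_j$ with compact support in $Y$. It also has a representative $\vartheta'_j$ with compact support in $U$ that equals $e_j^-$ on $B_j$ and vanishes on the other balls. Set
\[
\alpha_i=h_i+\sum_j(h_i\cdot e_j)\,\vartheta_j,\qquad\beta_j=\lambda e_j^-+(1-\lambda)\vartheta_j',\qquad\phi=(\alpha,\beta).
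\]
Then $[\beta_j]=e_j$. The classes $a_i=[\alpha_i]$ satisfy $a_i\cdot e_j=0$ and, as matrices, $(a_i\cdot a_l)\ge(h_i\cdot h_l)$. On $X-Y$, the $\alpha_i=h_i$ are SD and the $\beta_j$ are ASD. For $s\in\partial D^k$ this holds on all of $X$, so $\cD_Y(\phi)=0$ there.

Compute $\int_Y\phi^2$ as $\int_X\phi^2-\int_{X-Y}\phi^2$. The mixed block is zero. The $\alpha$-block is at least $(\int_Yh_i\wedge h_l)\ge0$. The $\beta$-block is $(-\delta_{jl}+\int_{X-Y}\langle\beta_j,\beta_l\rangle)\le0$, by the choice of $\kappa$ and $B$. Consequently,
\begin{equation}\label{blocks}
\Big|\int_Y\phi^2\Big|=\int_Y\Big(\sum_i\alpha_i\wedge\alpha_i-\sum_j\beta_j\wedge\beta_j\Big).
\end{equation}

Moreover, the sections $\alpha_i\otimes\beta_j$ are independent over $B$ for every $s$. If $\lambda>0$, this follows from the choice of $p_{n+1},\dots,p_N$. If $\lambda=0$, a relation with coefficients $c_{ij}$ restricts on $B_j$ to $(\sum_ic_{ij}h_i)\otimes e_j^-=0$, and unique continuation gives $c_{ij}=0$. Fix a smooth function $\zeta\geq0$ that is positive exactly on the interior of $B$. For a matrix $y=(y_{ij})$, put
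\[
\mu(y)=\zeta\sum y_{ij}\langle\alpha_i,\cdot\rangle\beta_j,\qquad(Ly)_{ij}=(\mu(y)\alpha_i,\beta_j).
\]
The operator $L$ is positive-definite, uniformly in $s$.
\smallskip

\emph{Step 2: approximate solutions.} Let $0<\eps<1$. Proposition \ref{p:defect} gives $\phi'=(\alpha',\beta')\in\phi+\cB_Y$ with $\cD_Y(\phi')<\eps^2$. Applying Lemma \ref{l:metric} at every point, with one small $\delta$, we get metrics $g'$ such that
\[
\int_Y|\phi'|^2_{g'}\le\Big|\int_Y\phi^2\Big|+2\eps^2 .
\]
We have $(\phi',g')=(\phi,g)$ on $X-Y$, and on all of $X$ if $s\in\partial D^k$. In particular, $g'\in\cM$. From now on, norms and decompositions refer to $g'$. By \eqref{blocks}, the last inequality says that
\[
\sum_i\|(\alpha_i')^-\|^2+\sum_j\|(\beta'_j)^+\|^2\le\eps^2 .
\]
If $\alpha_i'=a_i^++a_i^-+d\eta$, then $\|(\alpha_i')^-\|^2=\|a_i^-\|^2+\frac12\|d\eta\|^2$, and similarly for $\beta_j'$. Hence
\begin{equation}\label{close}
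\|\alpha'_i-a_i^+\|\le2\eps,\qquad\|\beta_j'-e_j^-\|\le2\eps,\qquad\|a_i^-\|\le\eps,\qquad\|e_j^+\|\le\eps .
\end{equation}
In particular, $\|a_i^+\|^2\le a_i\cdot a_i+1$ and $\|e_j^-\|^2\le2$. The $a_i^+$ form a basis of $\cH^+_{g'}$, since the $a_i$ span a maximal positive-definite subspace.
\smallskip

\emph{Step 3: correction.} The section $\mu(y)$ is supported in $B$, where neither the metric nor the forms have changed. Use \eqref{F} for the metric $g'$, and write
\[
F(\mu(y))(a_i^+,e_j)=(Ly)_{ij}+f(y)_{ij}.
\]
By \eqref{close} and $\|T\|\le1$, for small $y$ we have $|f(0)|\le C\eps$ and $|df(y)|\le C(\eps+|y|)$, with $C$ independent of $s$ and $\eps$. So for small $\eps$, the map $-L^{-1}f$ is a contraction of a fixed small ball. Its fixed point $y$ is continuous in $s$. It vanishes for $s\in\partial D^k$, where $f(0)=0$. By Lemma \ref{l:F}, the metrics $g'_{\mu(y)}$ give the required extension.
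\end{proof}

We now construct the retraction. By Lemma \ref{l:disk} and induction over cells, a map from a polyhedron to $\cG$ lifts to $\cZ$, and any two lifts are homotopic through lifts. In particular, there is a section $\sigma\colon\cG\to\cZ$. Proposition \ref{p:local} at $t=0$ gives a retraction $R_0\colon\cN_0\to\cZ$ over $\cG$, where $\cN_0$ is an open neighborhood of $\cZ$ in $\cM\times\cG$.

We claim that the identity of $\cZ$ is homotopic over $\cG$ to the map $(g,V)\mapsto\sigma(V)$. Give $\cM$ a distance function with convex balls, and give $\cM\times\cG$ the maximum distance. Let $\eps(z)$ be the minimum of $1$ and the distance from $z$ to the complement of $\cN_0$. Since $\cZ$ is separable and metrizable, it has a countable star-finite open cover whose $i$-th member lies within distance $\eps(z_i)/3$ of a point $z_i=(g_i,V_i)\in\cZ$. Its nerve $K$ is a locally finite polyhedron. Let $\kappa\colon\cZ\to K$ be given by a partition of unity, and let $\gamma\colon K\to\cM$ be the piecewise affine map sending the $i$-th vertex to $g_i$.

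If $z=(g,V)$ lies in the $i$-th member, then $\dist(g,g_i)\le\eps(z)/2$. So the segment from $z$ to $(\gamma\kappa(z),V)$ lies in $\cN_0$. Applying $R_0$ to it, we deform the identity to $z\mapsto R_0(\gamma\kappa(z),V)$. This map factors through
\[
O=\{(x,V)\in K\times\cG\mid(\gamma(x),V)\in\cN_0\},
\]
which is open in a polyhedron and hence is a polyhedron. The two lifts $R_0(\gamma(x),V)$ and $\sigma(V)$ of the projection $O\to\cG$ are homotopic through lifts. This proves the claim.

Denote the homotopy by $\Phi_t\colon\cZ\to\cZ$, with $\Phi_0$ the identity. Choose a continuous $\tau\colon\cM\times\cG\to[0,1]$ equal to $0$ on $\cZ$ and to $1$ near the complement of $\cN_0$. Send $z=(g,V)$ to $\Phi_{\tau(z)}(R_0(z))$ if $z\in\cN_0$, and to $\sigma(V)$ otherwise. This is a retraction $\cM\times\cG\to\cZ$ over $\cG$.
\smallskip

Finally, we use the Anderson--Kadec theorem: every infinite-dimensional separable Fr\'echet space is homeomorphic to $\ell^2$ \cite[Ch.\,VI]{BP}. The fiberwise exponential identifies $\cM$ with the space of $g_0$-symmetric endomorphisms of $TX$ vanishing on $X-U$. So $\cM\cong\ell^2$, and also $c_0(\ell^2)\cong\ell^2$. Lemma \ref{l:factor} now gives
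\[
\cZ\times\ell^2\cong\cG\times\ell^2\qquad\text{over }\cG .
\]
Let $\cZ_1\subset\cZ$ consist of the pairs in which $g$ has the same volume form as $g_0$. Since $\cH_g^-$ is conformally invariant, $\cZ$ is the product of $\cZ_1$ with the Fr\'echet space of smooth functions vanishing on $X-U$. Therefore, over $\cG$,
\[
\cZ\cong\cZ_1\times\ell^2\cong\cZ_1\times\ell^2\times\ell^2\cong\cZ\times\ell^2\cong\cG\times\ell^2 .
\]
This proves Theorem \ref{t:general}, and with it Theorems \ref{t:main} and \ref{t:period}. \qed

\end{document}
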